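\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Parabolic Problems of Arbitrary Order]{A Liouville-type Theorem and Universal Estimates for Superlinear Parabolic Problems of Arbitrary Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire solutions and blow-up rates for
$$u_t+(-\Delta)^s u=|u|^p\quad\mbox{in }\R^n,$$
where $s>0$ is arbitrary, so that the fourth order equation and the fractional heat equations are included. We prove that there is no nontrivial entire solution for any Sobolev subcritical $p>1$. This range is optimal. It follows that blow-up is always of type I, with a universal constant, and for integer $s$ this holds in bounded domains as well. For the nonlinearity $|u|^{p-1}u$ we prove type I blow-up in the whole subcritical range if $s\le1$, and for $(n-2)p<n+2$ if $s>1$. No monotonicity formula is used. The key tool is a covering argument which bounds the nonlinear term by the dissipation of energy.
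\end{abstract}

\maketitle

\section{Introduction}

We consider the superlinear parabolic equation
\begin{equation}\label{even}
u_t+(-\Delta)^su=|u|^p
\end{equation}
and its odd companion
\begin{equation}\label{odd}
u_t+(-\Delta)^su=|u|^{p-1}u,
\end{equation}
where $x\in\R^n$, $p>1$, and $s>0$ is a real number. The model case is $s=2$. Then \eqref{odd} is the gradient flow of the problem $\Delta^2u=|u|^{p-1}u$. For this elliptic problem D\'avila, Dupaigne, Wang and Wei \cite{DDWW} found a monotonicity formula, deduced from it a sharp Liouville theorem, and turned that theorem into a priori estimates. When $s=1$ the same three steps have been carried out for the flow, starting from the formula of Giga and Kohn \cite{GK}. For the fourth order flow no such formula is known. We show that it is not needed: the optimal Liouville theorem and the optimal a priori estimates hold for \eqref{even} at every order.

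\medskip

Write $A=(-\Delta)^s$, let $f(u)$ denote either right-hand side, and let $F$ be the primitive of $f$ with $F(0)=0$. We rely on two properties of the equations. The energy $\int\frac12|A^{1/2}u|^2-F(u)$ is dissipated at the rate $\int u_t^2$, and the set of solutions is preserved by
$$
u^\lambda(x,t)=\lambda^{\gamma}u(\lambda x,\lambda^{2s}t),\qquad \gamma=\frac{2s}{p-1}.
$$
This scaling multiplies both the energy and $\iint u_t^2$ by $\lambda^\sigma$, where
$$
\sigma=2s\,\frac{p+1}{p-1}-n=2p\gamma-n-2s .
$$
We have $\sigma>0$ if and only if $p$ is less than the Sobolev exponent
$$
p_S(n,s)=\begin{cases}+\infty&\text{if }n\le 2s,\\[1mm] \dfrac{n+2s}{n-2s}&\text{if }n>2s.\end{cases}
$$
By a \emph{solution} in $\R^n\times I$, where $I$ is an open interval, we mean a continuous function which is bounded on $\R^n\times I'$ for each compact $I'\subset I$ and satisfies the equation in the sense of distributions. This is meaningful because $|A\varphi|\le C(1+|x|)^{-n-2s}$ for test functions $\varphi$. A solution is \emph{entire} if $I=\R$. No sign condition is imposed.

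\begin{thm}\label{liouville}
Let $n\ge1$, $s>0$ and $1<p<p_S(n,s)$. Then the only entire solution of \eqref{even} is $u\equiv0$. If $s$ is an integer, this holds for all classical solutions in $\R^n\times\R$, whatever their growth.
\end{thm}

\begin{rmk}
The exponent is optimal. If $n>2s$ and $p=p_S(n,s)$, a positive multiple of $(1+|x|^2)^{-(n-2s)/2}$ is a steady state. For $s=2$ there are bounded positive steady states for every larger $p$ as well \cite{GG}. Theorem \ref{liouville} applies in particular to nonnegative solutions of \eqref{odd}.
\end{rmk}

The first consequence concerns the Cauchy problem.

\begin{thm}\label{cauchy}
Let $1<p<p_S(n,s)$. There is a constant $C=C(n,s,p)$ such that every solution of \eqref{even} in $\R^n\times(0,T)$, $0<T\le+\infty$, satisfies
$$
\|u(t)\|_{L^\infty(\R^n)}\le C\left(t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}\right),\qquad 0<t<T .
$$
\end{thm}

Thus blow-up is always of type I, and every global solution decays at least like $t^{-1/(p-1)}$. Solutions independent of $x$ show that both rates are attained.

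Now let $s=m$ be an integer. For an open set $D\subset\R^{n+1}$ and $(x,t)\in D$, let $d_D(x,t)$ be the supremum of the radii $r$ such that $B_r(x)\times(t-r^{2m},t+r^{2m})\subset D$.

\begin{thm}\label{domains}
Let $s=m$ be an integer and $1<p<p_S(n,m)$.
\begin{itemize}
\item[(i)] Every classical solution of \eqref{even} in an open set $D\subset\R^{n+1}$ satisfies
$$|\nabla^ku|\le C(n,m,p)\,d_D^{-\gamma-k},\qquad 0\le k\le 2m-1 .$$
\item[(ii)] Let $\Omega$ be a smooth bounded domain, and let $g\in C(\R)$ satisfy $g(u)/|u|^p\to1$ as $|u|\to\infty$. Let $u$ be a classical solution of $u_t+(-\Delta)^mu=g(u)$ in $\overline\Omega\times(0,T)$, with the Dirichlet conditions $u=\dots=\partial_\nu^{m-1}u=0$ or, if $m=2$, the Navier conditions $u=\Delta u=0$. Then
$$
\|u(t)\|_{L^\infty(\Omega)}\le C(\Omega,m,g)\left(1+t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}\right).
$$
\end{itemize}
\end{thm}

Equation \eqref{odd} has sign-changing periodic steady states of every amplitude, so it admits no universal estimate. One can still ask for the blow-up rate of a given solution.

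\begin{thm}\label{typeI}
Let $s>0$ and $1<p<p_S(n,\min\{s,1\})$. Every solution of \eqref{odd} in $\R^n\times(0,T)$, $T<+\infty$, satisfies
$$
\limsup_{t\to T}\,(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}<+\infty .
$$
If $s$ is an integer, the same is true of classical solutions in a smooth bounded domain with Dirichlet conditions.
\end{thm}

\begin{rmk}
Theorem \ref{typeI} covers the whole subcritical range if $s\le1$ or $n\le2$. If $s>1$ and $n\ge3$, we do not know whether it holds for $\frac{n+2}{n-2}\le p<p_S(n,s)$.
\end{rmk}

Let us review earlier work, beginning with $s=1$. The Liouville theorem for positive steady states is due to Gidas and Spruck \cite{GiS}. Its parabolic version was a long-standing conjecture. It was proved by Bidaut-V\'eron \cite{BV} for $p<n(n+2)/(n-1)^2$, by Quittner \cite{Q1} for $p<n/(n-2)$, and finally by Quittner \cite{Q2} in the whole subcritical range. The passage from Liouville theorems to universal estimates is due to Pol\'a\v cik, Quittner and Souplet \cite{PQS1,PQS2}. Type I blow-up for \eqref{odd} was established by Giga and Kohn \cite{GK} for positive solutions, and by Giga, Matsui and Sasayama \cite{GMS} in general. The works \cite{GK,GMS,Q2}, which reach the Sobolev exponent, all depend on the weighted energy of Giga and Kohn. For $s=1$ our arguments give short new proofs of the Liouville theorem of \cite{Q2} and of the rate in \cite{GMS}.

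For integer $s\ge2$, the steady Liouville theorem was proved by Lin \cite{Lin} and by Wei and Xu \cite{WX}. The elliptic formula of \cite{DDWW} now has counterparts for several other orders \cite{Bl,DDW,LWZ}. The flow is much less well understood. It has no comparison principle, and in similarity variables it loses the weighted gradient structure. Type I solutions were constructed by Ghoul, Nguyen and Zaag \cite{GNZ}, and the computations of Budd, Galaktionov and Williams \cite{BGW} indicate that there are also nonconstant self-similar profiles. As far as we know, the Liouville theorem and the blow-up rate for general solutions of \eqref{even} had been obtained only up to the Fujita exponent $1+2s/n$; see \cite{GP,PX}.

For $0<s<1$, Ferreira and de Pablo \cite{FP} obtained the type I rate below the Fujita exponent, and for solutions increasing in time. Deng, Sire, Wei and Wu \cite{DSWW} found a monotonicity formula for $s=\frac12$. They deduced the type I rate for $n\le4$ and $p$ below an exponent smaller than $p_S$.

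\medskip

We close with an outline of the proof of Theorem \ref{liouville}. On cylinders of unit size we compare the two quantities $\iint u_t^2$ and $\iint|u|^{2p}$. When the energy identity is localized, all the error terms are of lower order than $\iint|u|^{2p}$. This gives
$$\textstyle\iint u_t^2\le\eps\iint|u|^{2p}+C_\eps$$
in Section \ref{s:energy}. The main point is the reverse inequality
$$\textstyle\iint|u|^{2p}\le C\iint u_t^2+C .$$
There are no steady states (Section \ref{s:steady}), so a definite amount of energy is dissipated near each peak of $|u|$. This observation goes back to \cite{GK,Q1,Q2}. What we add in Section \ref{s:blow} is that $|u|$ is dominated everywhere by the scale invariant tails of a disjoint family of peaks, and that the $2p$-th power of such a tail is integrable exactly when $p$ is subcritical. The two inequalities give a universal bound on $\iint|u|^{2p}$, which after rescaling forces $u\equiv0$. Theorems \ref{domains} and \ref{typeI} are proved in Sections \ref{s:dom} and \ref{s:odd}.

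\section{Proof of the energy inequality}\label{s:energy}

For $z=(x,t)$ and $z'=(x',t')$ put
$$d(z,z')=\max\{|x-x'|,|t-t'|^{1/(2s)}\},\qquad Q_r(z)=\{z':d(z,z')<r\},$$
and $Q_r=Q_r(0)$. The function $d$ is a quasi-distance and $|Q_r|=cr^{n+2s}$. Constants depend only on $n,s,p$ unless we indicate otherwise. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\R^n)$. In this section $f$ is either nonlinearity and $p>1$ is arbitrary.

We localize with the square integrable weight
$$\rho(x)=(1+|x|^2)^{-\frac{n+2s}4}.$$
If $u$ is a solution, then $v=\rho u$ satisfies
\begin{equation}\label{veq}
v_t+Av=\rho f(u)+Bv,\qquad B=A-\rho A\rho^{-1}.
\end{equation}
For integer $s$, $B$ is a differential operator of order $2s-1$ with bounded coefficients. The general case is covered by the next lemma, which is proved in the appendix.

\begin{lem}\label{comm}
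{\rm(i)} $B=B_1+B_2$, where $B_1$ is bounded from $H^k$ to $H^{k-2s+1}$ for every real $k$, and $B_2$ is bounded on $L^2$.

{\rm(ii)} If $\phi$ and all its derivatives are bounded, then $\|[A^{1/2},\phi]v\|\le C\|v\|_{H^{(s-1)_+}}$, where $C$ depends on finitely many of these bounds.
\end{lem}

By interpolation, for every $\eps>0$,
\begin{align}
\|Bv\|&\le C\|v\|_{H^{(2s-1)_+}}\le\eps\|Av\|+C_\eps\|v\|,\label{B1}\\
|\langle Bv,v\rangle|&\le \eps\|A^{1/2}v\|^2+C_\eps\|v\|^2.\label{B2}
\end{align}

\begin{lem}\label{reg}
If $u$ is a solution in $\R^n\times I$, then $v\in L^2_{loc}(I;H^{2s})$ and $v_t\in L^2_{loc}(I;L^2)$.
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(I)$ and $w=\chi v$. Then $w\in L^2(\R^{n+1})$ and
$$(\partial_t+A+1)w-B_1w\in L^2(\R^{n+1}).$$
Taking the Fourier transform in $(x,t)$, we see that $w\in L^2(\R;H^k)$ implies $w\in L^2(\R;H^{\min\{k+1,2s\}})$. After finitely many steps $w\in L^2(\R;H^{2s})$, and then the equation gives $w_t\in L^2$.
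\end{proof}

For a bounded entire solution we define
$$
\cN(u)=\sup_{z}\iint_{Q_1(z)}|u|^{2p},\qquad \cD(u)=\sup_z\iint_{Q_1(z)}u_t^2 .
$$
Note that $\cN(u)$ is finite.

\begin{prop}\label{energy}
For every $\eps>0$ there is $C_\eps$ such that every bounded entire solution satisfies
$$\cD(u)\le\eps\,\cN(u)+C_\eps .$$
\end{prop}

\begin{proof}
By translation it suffices to consider $Q_1$. Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $(-1,1)$. In this proof integrals and $L^2$ norms are taken over $\R^n\times(-2,2)$. The function $w=\chi v$ solves
$$
w_t+Aw=\chi\rho f(u)+G,\qquad G=\chi'v+Bw .
$$
Since $\iint w_tAw=0$, we have $\|Aw\|_2\le\|\rho f(u)\|_2+\|G\|_2$. Together with \eqref{B1} this gives, for small $\eps$,
\begin{equation}\label{Gest}
\|G\|_2\le2\eps\|\rho f(u)\|_2+C_\eps\|v\|_2 .
\end{equation}
Now multiply the equation by $w_t$. As $f(u)u_t=\partial_tF(u)$, an integration by parts in $t$ yields
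$$
\iint w_t^2=\iint\chi\chi'\rho^2\big(uf(u)-2F(u)\big)+\iint Gw_t .
$$
Hence, by \eqref{Gest},
$$
\iint w_t^2\le 8\eps^2\iint\rho^2|u|^{2p}+C_\eps\iint\rho^2\left(u^2+|u|^{p+1}\right).
$$
Both $2$ and $p+1$ are less than $2p$, so by Young's inequality the last term is at most $\eps\iint\rho^2|u|^{2p}+C_\eps$. Finally $\iint\rho^2|u|^{2p}\le C\cN(u)$, and $w_t=\rho u_t$ on $Q_1$.
\end{proof}

\section{Steady states}\label{s:steady}

The following bound comes from the test function method of Mitidieri and Pohozaev \cite{MP}. It will also control the nonlocal tails in Section \ref{s:blow}.

\begin{lem}\label{Lp}
Every bounded entire solution of \eqref{even} satisfies
$$\sup_z\iint_{Q_1(z)}|u|^p\le C .$$
\end{lem}

\begin{proof}
Call the supremum $M$; it is finite. Test the equation with translates of a fixed $\varphi\in C_c^\infty(Q_2)$ such that $\varphi\ge0$ and $\varphi=1$ on $Q_1$. Since $|\varphi_t|+|A\varphi|\le C(1+|x|)^{-n-2s}$, we get
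$$M\le C\sup_z\iint_{Q_1(z)}|u|\le CM^{1/p}.\qedhere$$
\end{proof}

We use a theorem of Y.~Y.~Li \cite{Li}; see also Chen, Li and Ou \cite{CLO}. It states that if $0<2s<n$ and $1<p<\frac{n+2s}{n-2s}$, the equation
\begin{equation}\label{inteq}
U(x)=\int_{\R^n}\frac{U(y)^p}{|x-y|^{n-2s}}\,dy
\end{equation}
has no positive locally bounded solution.

\begin{thm}\label{steady}
Let $1<p<p_S(n,s)$. If $U$ is bounded and continuous and $AU=|U|^p$ in $\R^n$, then $U\equiv0$.
\end{thm}

\begin{proof}
Lemma \ref{Lp}, applied to the rescalings of $U$, gives
\begin{equation}\label{morrey}
\int_{B_R(x)}|U|^p\le CR^{n-2s-\gamma}\qquad\text{for all }x\in\R^n,\ R>0 .
\end{equation}
If $n\le2s$, let $R\to\infty$. If $n>2s$, let $W=I_{2s}(|U|^p)$, where $I_{2s}$ is the Riesz potential that inverts $A$. By \eqref{morrey} and a dyadic decomposition, $W$ is bounded, and the averages of $W$ and $|U|$ over $B_R$ are $O(R^{-\gamma})$.

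By density the equation can be tested with Schwartz functions. If $\widehat\varphi\in C_c^\infty(\R^n\setminus\{0\})$, testing with $I_{2s}\varphi$ gives $\int U\varphi=\int W\varphi$. So the Fourier transform of $U-W$ is supported at the origin. Being bounded, $U-W$ is constant, and the decay of the averages shows that $U=W$. If $U\not\equiv0$, then $U>0$ and a multiple of $U$ solves \eqref{inteq}, which is impossible.
\end{proof}

\section{The blow up analysis}\label{s:blow}

In this section we prove Theorem \ref{cauchy} and the first assertion of Theorem \ref{liouville}. We assume that $1<p<p_S(n,s)$. The first lemma holds for both nonlinearities.

\begin{lem}\label{compact}
Let $u_j$ be solutions in $\R^n\times(-T_j,T_j)$, with $T_j\to\infty$. Suppose that there are $M$ and $L_j\to\infty$ such that $|u_j|\le M$ in $Q_{L_j}$, and that $\iint_{Q_1(z)}|u_j|^p\le M$ for all unit cylinders in the domain of $u_j$. Then a subsequence converges at every point to a bounded entire solution.
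\end{lem}

\begin{proof}
The fundamental solution $P$ of $\partial_t+A$ vanishes for $t<0$ and obeys the standard bound
$$|P(x,t)|\le Ct\,\big(t^{1/(2s)}+|x|\big)^{-n-2s}.$$
Take a smooth $\zeta(t)$ equal to $1$ for $t\le\frac12$ and to $0$ for $t\ge1$, and put $K_1=\zeta P$, $K_0=-\zeta'P$. These kernels are integrable on $\R^{n+1}$, supported in $\{0\le t\le1\}$, and $O(|x|^{-n-2s})$. Moreover $(\partial_t+A)K_1=\delta_0-K_0$. Convolving the equation with $K_1$, we obtain
$$u_j=K_0*u_j+K_1*f(u_j).$$
Along a subsequence, $u_j1_{Q_{L_j}}\to U$ and $f(u_j)1_{Q_{L_j}}\to\Phi$ weakly-$*$ in $L^\infty$. At a fixed point $z$, the region outside $Q_{L_j}$ contributes $O(L_j^{-2s})$ to the two convolutions, because of the bound on unit cylinders. Hence $u_j(z)$ converges to the value at $z$ of the continuous function $K_0*U+K_1*\Phi$. By dominated convergence this function is $U$, and $\Phi=f(U)$. The same tail estimate allows us to pass to the limit in the weak formulation.
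\end{proof}

If $u(z)\ne0$, the natural length scale at $z$ is
$$r(z)=|u(z)|^{-1/\gamma}.$$
We call $z$ an \emph{$L$-peak} if $|u|\le2|u(z)|$ in $Q_{Lr(z)}(z)$. The next statement is a form of the doubling lemma of \cite{PQS1}.

\begin{lem}\label{doubling}
There is a constant $C_*$ with the following property. Let $u(z)\neq0$ and $L>0$, and let $u$ be defined and bounded in $Q=Q_{C_*Lr(z)}(z)$. Then there is an $L$-peak $z'$ such that $r(z')\le r(z)$ and $Q_{Lr(z')}(z')\subset Q$.
\end{lem}

\begin{proof}
Start from $z_0=z$. If $z_k$ is not an $L$-peak, choose $z_{k+1}\in Q_{Lr(z_k)}(z_k)$ with $|u(z_{k+1})|>2|u(z_k)|$. Then $r(z_k)\le2^{-k/\gamma}r(z)$. The displacements in space and in time are bounded by convergent geometric series, so all the cylinders stay in $Q$ if $C_*$ is large. The process stops because $u$ is bounded in $Q$.
\end{proof}

\begin{lem}\label{peak}
There are $L\ge1$ and $c_*>0$ such that, for every bounded entire solution $u$ of \eqref{even} and every $L$-peak $z$ of $u$,
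$$\iint_{Q_{Lr(z)}(z)}u_t^2\ge c_*\,r(z)^{-\sigma}.$$
\end{lem}

\begin{proof}
Otherwise, after translating and rescaling, we find bounded entire solutions $u_j$ with
$$|u_j(0)|=1,\qquad |u_j|\le2\ \text{ in }Q_j,\qquad \iint_{Q_j}(\partial_tu_j)^2\le\frac1j .$$
By Lemmas \ref{Lp} and \ref{compact}, a subsequence converges to a bounded entire solution $U$ with $|U(0)|=1$ and $U_t=0$. This contradicts Theorem \ref{steady}.
\end{proof}

We can now reverse Proposition \ref{energy}.

\begin{prop}\label{cover}
Every bounded entire solution of \eqref{even} satisfies
$$\cN(u)\le C\,\cD(u)+C .$$
\end{prop}

\begin{proof}
Let $L$ be given by Lemma \ref{peak} and let $\Lambda=2^{\max\{1,1/(2s)\}}$. In this proof a \emph{peak} means a $\Lambda L$-peak, and the \emph{cylinder} of a peak $z$ is the smaller set $Q_{Lr(z)}(z)$.

Suppose that the cylinders of two peaks $z,z'$ meet, and that $r(z')\le r(z)$. Then $z'\in Q_{\Lambda Lr(z)}(z)$, so $|u(z')|\le2|u(z)|$. Thus
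\begin{equation}\label{comparable}
r(z)\le2^{1/\gamma}r(z').
\end{equation}
Choose a maximal family $\{z_i\}$ of peaks whose cylinders are pairwise disjoint, and put $r_i=r(z_i)$.

Let $z$ be any point with $u(z)\ne0$. By Lemma \ref{doubling} there is a peak $z'$ with $r(z')\le r(z)$ and $d(z,z')\le Cr(z)$. By maximality its cylinder meets the cylinder of some $z_i$. Using \eqref{comparable} we get $r_i\le Cr(z')$ and $d(z',z_i)\le Cr(z')$. Hence
\begin{equation}\label{near}
r_i+d(z,z_i)\le Cr(z),\qquad\text{that is,}\qquad |u(z)|\le C\big(r_i+d(z,z_i)\big)^{-\gamma}.
\end{equation}

Let $\mathcal I$ be the set of indices that arise in this way from points $z\in Q_1$ with $|u(z)|\ge1$. For such points $r(z)\le1$. By \eqref{near}, the cylinders of the peaks $z_i$, $i\in\mathcal I$, lie in $Q_{R_0}$ for a universal $R_0$, and
$$
|u(z)|^{2p}\le1+C\sum_{i\in\mathcal I}\big(r_i+d(z,z_i)\big)^{-2p\gamma}\qquad\text{in }Q_1 .
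$$
Since $2p\gamma=n+2s+\sigma$ and $\sigma>0$,
$$
\iint_{\R^{n+1}}\big(r_i+d(z,z_i)\big)^{-2p\gamma}\,dz=Cr_i^{-\sigma}.
$$
Lemma \ref{peak} and the disjointness of the cylinders now give
$$
\iint_{Q_1}|u|^{2p}\le C+C\sum_{i\in\mathcal I}r_i^{-\sigma}\le C+C\iint_{Q_{R_0}}u_t^2\le C+C\,\cD(u).
$$
The same estimate holds for the translates of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville} for bounded solutions]
Combine Propositions \ref{energy} and \ref{cover}, with $\eps$ small. Since $\cN(u)$ is finite, we obtain $\cN(u)\le C$, where $C$ does not depend on $u$. Applied to $u^R$, this says that
$$\iint_{Q_R}|u|^{2p}\le CR^{-\sigma}.$$
Letting $R\to\infty$ we conclude that $u\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cauchy}]
We argue by rescaling, as in \cite{PQS2}. By restricting to compact subintervals, it is enough to treat bounded solutions with $T<\infty$. If the estimate fails, there are such solutions $u_j$ on $(0,T_j)$ for which
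$$
M_j=\sup_{x,t}\,\delta_j(t)^{\frac1{p-1}}|u_j(x,t)|\to\infty,\qquad\delta_j(t)=\min\{t,T_j-t\}.
$$
Choose $z_j=(x_j,t_j)$ at which this expression is at least $M_j/2$, and let $r_j=|u_j(z_j)|^{-1/\gamma}$. Then $\delta_j(t_j)/r_j^{2s}\to\infty$, and
$$|u_j(x,t)|\le2^{\frac p{p-1}}|u_j(z_j)|\qquad\text{for }|t-t_j|<\delta_j(t_j)/2 .$$
By Lemma \ref{compact}, a subsequence of $r_j^\gamma u_j(x_j+r_jx,t_j+r_j^{2s}t)$ converges to a bounded entire solution $U$ with $|U(0)|=1$. We have just excluded this.
\end{proof}

For an arbitrary entire solution, apply Theorem \ref{cauchy} on the interval $(t-T,t+T)$ and let $T\to\infty$. This proves the first assertion of Theorem \ref{liouville}.

\section{Estimates in domains}\label{s:dom}

Here $s=m$ is an integer and $1<p<p_S(n,m)$. We use the local $L^q$ estimates of Solonnikov \cite{So}. If $u$ and $u_t+Au$ are bounded in $Q_2$, they bound $u_t$ and $\nabla^{2m}u$ in $L^q(Q_1)$ for every $q<\infty$. They hold up to the lateral boundary under Dirichlet or Navier conditions, uniformly for the dilated domains $\lambda\Omega$, $\lambda\ge1$. So locally bounded sequences of solutions are locally compact, together with their space derivatives of order less than $2m$. This replaces Lemma \ref{compact}, and no bound on tails is required.

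\subsection{The interior estimate}

\begin{proof}[Proof of Theorem \ref{domains} (i)]
If the estimate fails for $k=0$, there are solutions $u_j$ in open sets $D_j$ and points $z_j$ with $d_{D_j}(z_j)>2C_*j\,r(z_j)$. Lemma \ref{doubling} provides a $j$-peak $z_j'$ of $u_j$. After rescaling at $z_j'$ we have solutions in $Q_j$, bounded by $2$ and of modulus $1$ at the origin. A subsequence converges to a nontrivial bounded entire solution, contrary to Section \ref{s:blow}. The cases $k\ge1$ follow from the local estimates at the scale $d_D/4$.
\end{proof}

Taking $D=\R^{n+1}$ completes the proof of Theorem \ref{liouville}.

\subsection{The half-space}

Let $\R^n_+=\{x_1>0\}$. On its boundary we impose the Dirichlet conditions or, if $m=2$, the Navier conditions.

\begin{lem}\label{halfsteady}
Every bounded classical solution of $AU=|U|^p$ in $\R^n_+$ satisfying these conditions vanishes.
\end{lem}

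\begin{proof}
By the local estimates, the derivatives of $U$ of order less than $2m$ are bounded.

For the Dirichlet conditions we use two results of Reichel and Weth \cite{RW}. First, a function with these bounds and boundary values, and with $AU\ge0$, is the Green potential of $AU$. Since the Green function of the half-space is positive, $U\ge0$. Second, for subcritical $p>1$ the Dirichlet problem for $AU=U^p$ in $\R^n_+$ has no nontrivial bounded nonnegative solution.

For the Navier conditions put $V=-\Delta U$. The maximum principle for bounded functions in a half-space gives $V\ge0$ and then $U\ge0$. If $U\not\equiv0$, both functions are positive. A bounded positive solution of the system $-\Delta U=V$, $-\Delta V=U^p$ that vanishes on $\partial\R^n_+$ is increasing in $x_1$, by \cite[Theorem 2]{D} or \cite[Theorem 10]{Si}. The limit of $U(\cdot+ke_1)$ as $k\to\infty$ then contradicts Theorem \ref{steady}.
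\end{proof}

\begin{prop}\label{half}
Every bounded classical solution of \eqref{even} in $\R^n_+\times\R$ satisfying the boundary conditions vanishes.
\end{prop}

\begin{proof}
Intersect all cylinders with $\R^n_+\times\R$, and define $\cN$ and $\cD$ accordingly. We check the two inequalities between them.

For a cylinder centered at $(x_0,t_0)$ use the weight $\tilde\rho(x)=\rho(x-x_0)+\rho(x-\bar x_0)$, where $\bar x_0$ is the mirror image of $x_0$. It is even in $x_1$, so $v=\tilde\rho u$ satisfies the same boundary conditions as $u$. With these conditions $A$ is self-adjoint in $L^2(\R^n_+)$, and $\|v\|_{H^{2m}}\le C(\|Av\|+\|v\|)$. Since $|\nabla^k\tilde\rho|\le C_k\tilde\rho$, the corresponding $B$ is a differential operator of order $2m-1$ with bounded coefficients. Hence \eqref{B1} holds. The conclusion of Lemma \ref{reg} follows from the local estimates, and the proof of Proposition \ref{energy} applies without change.

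In the proof of Lemma \ref{peak}, the rescaled domains now converge to $\R^n$ or to a half-space. The limit is excluded by Theorem \ref{steady} or by Lemma \ref{halfsteady}. Lemma \ref{doubling} and the covering argument apply to the extension of $u$ by zero. So Proposition \ref{cover} holds too, and $\cN(u)\le C$. As $\R^n_+$ is invariant under dilations, we conclude as before.
\end{proof}

\subsection{Bounded domains}

\begin{proof}[Proof of Theorem \ref{domains} (ii)]
Repeat the proof of Theorem \ref{cauchy} with $\delta_j(t)=\min\{1,t,T_j-t\}$. Now $|u_j(z_j)|\to\infty$, so $r_j\to0$. The rescaled nonlinearities $r_j^{p\gamma}g(r_j^{-\gamma}\,\cdot\,)$ converge locally uniformly to $|\cdot|^p$. Along a subsequence, the domains $(\Omega-x_j)/r_j$ converge to $\R^n$ or to a half-space. The limit of the rescaled solutions is bounded and nontrivial, and it is classical by Schauder estimates. This contradicts Theorem \ref{liouville} or Proposition \ref{half}.
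\end{proof}

\begin{rmk}
For integer $s$, the form of the nonlinearity matters only through Theorem \ref{steady}. The same proof therefore gives a general principle. Let $F\in C^1(\R^N)$ be positively homogeneous of degree $p+1$, with $1<p<p_S(n,s)$, and let $\mathcal K\subset\R^N$ be a closed cone. If the system $u_t+Au=\nabla F(u)$ has no nontrivial bounded steady state with values in $\mathcal K$, then it has no nontrivial bounded entire solution with values in $\mathcal K$. For $s=1$, compare \cite{Q2}.
\end{rmk}

\section{The odd nonlinearity}\label{s:odd}

In this section we prove Theorem \ref{typeI}. Set
$$q=\frac{p+1}{p-1},\qquad\nu=\min\{s,1\},\qquad\beta=q-\frac n{2\nu}.$$
The hypothesis on $p$ says that $\beta>0$. Peaks need not dissipate energy any more. Instead we carry an energy bound from the initial time down to the scale of a peak.

For a solution $u$ of \eqref{odd} and $R>0$, let $v=\rho(\cdot/R)u$ and
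$$
X_R(t)=\int\rho(x/R)^2|u|^{p+1},\qquad Y_R(t)=\|A^{1/2}v\|^2,\qquad E_R=\frac{Y_R}2-\frac{X_R}{p+1}.
$$
By Lemma \ref{reg} these functions are locally absolutely continuous in $t$. The three lemmas below are scale invariant, so in their proofs we take $R=1$ and drop the subscript.

From \eqref{veq} and H\"older's inequality,
\begin{gather}
\langle v,v_t\rangle=X-Y+\langle Bv,v\rangle,\qquad \|v\|^2\le CX^{\frac2{p+1}},\label{id1}\\
E'=-\|v_t\|^2+\langle Bv,v_t\rangle .\label{id2}
\end{gather}
Also
$$\frac{p+3}2E+X-Y=\frac{p-1}4Y+\frac{p-1}{2(p+1)}X .$$
Hence \eqref{id1} and \eqref{B2} give, for some $c_0>0$,
\begin{equation}\label{virial}
c_0(X+Y)\le\frac{p+3}2E+\langle v,v_t\rangle+C .
\end{equation}

Fix a smooth probability density $\psi$, supported in $[-\frac12,\frac12]$ and positive on $[-\frac14,\frac14]$, with $|\psi'|\le C\psi^{2/(p+1)}$. A high power of a bump function will do. For a compact interval $J$, let $\psi_J$ be the probability density on $J$ obtained from $\psi$ by translation and dilation. The first lemma is a localized form of Levine's argument \cite{Le}.

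\begin{lem}\label{lemA}
There is $C_1>0$ such that, whenever $|J|\le R^{2s}$,
$$\int\psi_J(X_R+Y_R)\,dt\le C_1\int\psi_JE_R\,dt+CR^n|J|^{-q}.$$
\end{lem}

\begin{proof}
Integrate \eqref{virial} against $\psi_J$. We have $\int\psi_J\langle v,v_t\rangle=-\frac12\int\psi_J'\|v\|^2$. By \eqref{id1} and Young's inequality,
$$
|\psi_J'|\,\|v\|^2\le C|J|^{-1-\frac1q}(\psi_JX)^{\frac2{p+1}}\le c_0\psi_JX+C|J|^{-1-q}.
$$
Since $|J|\le1$, the claim follows.
\end{proof}

The next lemma tells how far energy can travel in a given time. If $s>1$, it spreads diffusively rather than at the rate given by the scaling, as in the extended dissipative systems of Gallay and Slijep\v cevi\'c \cite{GaS}. This is the reason for the restriction on $p$.

\begin{lem}\label{lemB}
Suppose that $|u|\le\ell^{-\gamma}$ on $\R^n\times[a,b]$, that $h\ge\ell^{2s}$, and that $b-a\le2h$. Put
$$R=\ell\,(h/\ell^{2s})^{\frac1{2\nu}} .$$
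Then $h\le R^{2s}$, and for $t\in[a,b]$,
$$E_R(t)+\frac18\int_a^t\|v_t\|^2\le C\big(Y_R(a)+R^nh^{-q}\big).$$
\end{lem}

\begin{proof}
The first assertion holds because $s\ge\nu$. When $R=1$ we have $\ell\le1$ and $\mu:=1/h=\ell^{2\nu-2s}\ge1$. We claim that
\begin{equation}\label{flux}
\|Bv\|^2\le\frac12\|v_t\|^2+C\mu(X+Y+1).
\end{equation}
If $s\le1$, this follows from \eqref{B1} and \eqref{id1}, since $(2s-1)_+\le s$. Let $s>1$. Splitting the frequencies at $|\xi|=1/\lambda$, we have for $0<\lambda\le1$
\begin{equation}\label{interp}
\|Bv\|^2\le C\|v\|^2_{H^{2s-1}}\le C\lambda^2\|Av\|^2+C\lambda^{2-2s}\big(Y+\|v\|^2\big).
\end{equation}
By \eqref{veq} and the bound $|u|^{p-1}\le\ell^{-2s}$,
$$\|Av\|^2\le3\big(\|v_t\|^2+\ell^{-2s}X+\|Bv\|^2\big).$$
Taking for $\lambda$ a small fixed multiple of $\ell$, we obtain \eqref{flux}.

Now \eqref{id2} and \eqref{flux} give
$$E'\le-\frac14\|v_t\|^2+C_2\,\mu(X+Y+1).$$
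To estimate $X+Y$, we insert in \eqref{virial} the inequality
$$
|\langle v,v_t\rangle|\le\frac\eps\mu\|v_t\|^2+C_\eps\mu X^{\frac2{p+1}}\le\frac\eps\mu\|v_t\|^2+\frac{c_0}2X+C_\eps\mu^q .
$$
For small $\eps$ we arrive at
$$E'+\frac18\|v_t\|^2\le C_3\,\mu E+C\mu^{1+q},$$
where $C_3>0$ is fixed and $E$ may have either sign. Multiply by $e^{-C_3\mu t}$ and integrate. The lemma follows because $\mu(b-a)\le2$ and $E(a)\le Y(a)$.
\end{proof}

\begin{lem}\label{lemC}
If $0<\kappa R\le R'\le R$, then $Y_{R'}\le8Y_R+X_R+C(\kappa)R^{-\sigma}$.
\end{lem}

\begin{proof}
The function $\phi=\rho(\cdot/R')/\rho$ satisfies $0<\phi\le1$, and its derivatives are bounded in terms of $\kappa$. By Lemma \ref{comm} (ii) and interpolation,
$$\|A^{1/2}(\phi v)\|\le2\|A^{1/2}v\|+C(\kappa)\|v\|.$$
Square this and use \eqref{id1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typeI}]
After a shift in time we may assume that $u$ is a solution on an open interval containing $[0,T)$.

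\emph{Step 1. Rescaling.} Suppose that the conclusion fails. Then there are times $T_i<T$ such that the finite numbers
$$M_i=\sup_{\R^n\times[0,T_i)}(T_i-t)^{\frac1{p-1}}|u(x,t)|$$
tend to infinity. Choose $(x_i,t_i)$ where this expression is at least $M_i/2$. Then $t_i\to T$. Define $\lambda_i\to0$ by $\lambda_i^{-\gamma}=M_i(T_i-t_i)^{-1/(p-1)}$, and put
$$u_i(x,t)=\lambda_i^\gamma u(x_i+\lambda_ix,t_i+\lambda_i^{2s}t).$$
The numbers $\tau=M_i^{p-1}$ and $h_0=t_i\lambda_i^{-2s}$ tend to infinity with $i$, and
\begin{equation}\label{sup}
|u_i(0)|\ge\frac12,\qquad|u_i(x,t)|\le(1-t/\tau)^{-\frac1{p-1}}\quad\text{for }-h_0\le t<\tau .
\end{equation}
From now on $i$ is large, and $X_R,Y_R,E_R$ refer to $u_i$.

Let $\theta\in(0,\frac12]$ be a constant to be chosen. Define
$$
h_j=\theta^jh_0,\qquad\ell_j^{2s}=\frac12\max\Big\{1,\frac{h_{j+1}}\tau\Big\},\qquad R_j=\ell_j\Big(\frac{h_j}{\ell_j^{2s}}\Big)^{\frac1{2\nu}},
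$$
and $\omega_j=R_j^nh_j^{-q}$. We consider only those $j$ with $h_j\ge1$; for them $h_j\ge\ell_j^{2s}$. Since $\theta\ell_j^{2s}\le\ell_{j+1}^{2s}\le\ell_j^{2s}$,
\begin{equation}\label{ratio}
\theta^{\frac1{2\nu}}R_j\le R_{j+1}\le R_j,\qquad\omega_j\le\theta^\beta\omega_{j+1}.
\end{equation}

\emph{Step 2. Iteration.} We claim that there are times $a_j\in[-h_j,-h_j/2]$ such that
\begin{equation}\label{claim}
Y_{R_j}(a_j)\le M\omega_j,
\end{equation}
where $M$ depends on $u$ but not on $i$ or $j$.

The quotient of the two sides is scale invariant, so for $j=0$ we may work in the original variables. There $h_0$ becomes $t_i\in[T/2,T]$, and $R_0$ becomes a radius $R$ with $R^{2s}\ge T/2$. By \eqref{id1} and \eqref{B2}, after scaling,
$$\frac d{dt}\|v\|^2+Y_R\le2X_R+CR^{-2s}\|v\|^2 .$$
Since $u$ is bounded for $0\le t\le T/4$, this gives $\int_0^{T/4}Y_R\le C(u)R^n$, wherever the weight is centered. We take $a_0$ corresponding to a time in $[0,T/4]$ at which $Y_R$ does not exceed its mean.

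Suppose that $a_j$ has been found. By \eqref{sup}, $|u_i|\le\ell_j^{-\gamma}$ on the interval $[a_j,-h_{j+1}/2]$. Lemma \ref{lemB} shows that on this interval
$$E_{R_j}\le C\big(Y_{R_j}(a_j)+\omega_j\big).$$
Apply Lemma \ref{lemA} on the subinterval $J=[-h_{j+1},-h_{j+1}/2]$. It provides $a_{j+1}\in J$ with
$$(X_{R_j}+Y_{R_j})(a_{j+1})\le CY_{R_j}(a_j)+C\theta^{-q}\omega_j .$$
We have $R_j^{-\sigma}\le\omega_j$ because $h_j\le R_j^{2s}$. So Lemma \ref{lemC} and \eqref{ratio} give
$$
\frac{Y_{R_{j+1}}(a_{j+1})}{\omega_{j+1}}\le C_4\,\theta^\beta\,\frac{Y_{R_j}(a_j)}{\omega_j}+C(\theta),
$$
where $C_4$ does not depend on $\theta$. We fix $\theta$ so that $C_4\theta^\beta\le\frac12$, and \eqref{claim} follows.

\emph{Step 3. Conclusion.} Fix $S\ge1$. For large $i$ there is $j$ with $S\le h_j\le S/\theta\le\tau/2$. For this $j$ we have $\ell_j^{2s}=\frac12$, $R_j=c\,h_j^{1/(2\nu)}$ and $\omega_j\le CS^{-\beta}$. By \eqref{sup}, $|u_i|\le\ell_j^{-\gamma}$ on the whole interval $[a_j,h_j]$. Lemma \ref{lemB} and \eqref{claim} then give
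$$
E_{R_j}(t)\le C(u)S^{-\beta}-\frac18\int_{-S/2}^{S/2}\|v_t\|^2\qquad\text{for }t\in J:=[h_j/2,h_j].
$$
Inserting this in Lemma \ref{lemA}, we find
\begin{equation}\label{final}
\int\psi_JX_{R_j}\,dt+\int_{-S/2}^{S/2}\int\rho(x/R_j)^2(\partial_tu_i)^2\le C(u)S^{-\beta}.
\end{equation}

By \eqref{sup} and Lemma \ref{compact}, a subsequence of $u_i$ converges to a bounded entire solution $U$ with $|U(0)|\ge\frac12$. Let $i\to\infty$ and then $S\to\infty$ in \eqref{final}. The second term shows that $U_t=0$. The first term then shows that $\int_{B_1}|U|^{p+1}\le C(u)S^{-\beta}$ for every $S$. Hence $U=0$ in $B_1$, a contradiction.

\emph{Step 4. Bounded domains.} Let $s=m$ be an integer, and consider the Dirichlet problem in $\Omega$. All integrals are now taken over the relevant dilate of $\Omega$, and $Y_R=\int|\nabla^mv|^2$. We have $v\in H^{2m}\cap H_0^m$. The identities \eqref{id1} and \eqref{id2} are unchanged. So are \eqref{B2} and Lemma \ref{lemC}, which involve only the extension of $v$ by zero as an element of $H^m(\R^n)$.

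Elliptic regularity and interpolation in $\Omega$ give
$$\|\nabla^kv\|\le C(\Omega)\,\|Av\|^{\frac{k-m}m}\|\nabla^mv\|^{\frac{2m-k}m},\qquad m\le k\le2m .$$
These inequalities are invariant under dilations of $\Omega$, and they imply \eqref{interp}. Thus Lemmas \ref{lemA}--\ref{lemC} hold with constants depending also on $\Omega$. Steps 1--3 can be repeated, with the local estimates of Section \ref{s:dom} in place of Lemma \ref{compact}. The limit $U$ is then defined in $\R^n$ or in a half-space, and the contradiction is the same.
\end{proof}

\appendix
\section{Proof of Lemma \ref{comm}}

Let $\alpha>0$. The operator $(-\Delta)^{\alpha/2}$ is convolution with a distribution $k$ which equals a multiple of $|x|^{-n-\alpha}$ away from the origin. Take $\eta\in C_c^\infty(B_1)$ equal to $1$ near the origin, and write
$$(-\Delta)^{\alpha/2}=A_1+A_2,\qquad A_1=(\eta k)*,\qquad A_2=((1-\eta)k)* .$$
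The kernel of $A_2$ is bounded by $C\langle x\rangle^{-n-\alpha}$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. In particular $A_2$ is bounded on $L^2$. The symbol of $A_1$ is smooth, and at infinity it differs from $|\xi|^\alpha$ by a function that decays rapidly with all its derivatives. So $A_1$ is a pseudodifferential operator of order $\alpha$.

For (ii) take $\alpha=s$. The commutator $[A_1,\phi]$ has order $s-1$, and $[A_2,\phi]$ is bounded on $L^2$.

For (i) take $\alpha=2s$ and $B_i=A_i-\rho A_i\rho^{-1}$. The kernel of $B_1$ is
$$\Big(1-\frac{\rho(x)}{\rho(y)}\Big)(\eta k)(x-y).$$
Since $|\nabla^j\rho|\le C_j\rho$, the first factor and all its derivatives are bounded for $|x-y|\le2$. It vanishes on the diagonal. By the symbolic calculus $B_1$ has order $2s-1$.

The kernel of $\rho A_2\rho^{-1}$ is bounded by
$$C\langle x-y\rangle^{-n-2s}\Big(\frac{\langle y\rangle}{\langle x\rangle}\Big)^{\frac n2+s}.$$
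Where $\langle y\rangle\le2\langle x\rangle$, this is dominated by an integrable convolution kernel. Elsewhere $|x-y|\ge\langle y\rangle/2$, and it is dominated by $C\rho(x)\rho(y)$, which belongs to $L^2(\R^{2n})$. Hence $B_2$ is bounded on $L^2$. \qed

\end{document}
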